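\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmpinched}{Theorem \ref{thm:pinched}}
\newtheorem*{thmspec}{Theorem \ref{thm:spectral}}
\newtheorem*{corklein}{Corollary \ref{cor:kleinian}}
\newtheorem*{thmwalk}{Theorem \ref{thm:walk}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\numberwithin{equation}{section}

\title{Incoherence of negatively curved manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
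\maketitle

\begin{abstract}
We prove that a complete $n$-manifold of finite volume with sectional curvature in $[-b^2,-1]$ has incoherent fundamental group once $n\geq Cb^4$, where $C$ is an absolute constant. More generally, dividing a pinched Hadamard manifold by a coherent group lowers the bottom of the spectrum by only $o(n^2)$. In particular, a coherent Kleinian group in $\HH^n$ has critical exponent at most $n/2+o(n)$, and the factor $1/2$ is optimal. These results come from a criterion for groups acting on hyperbolic spaces: if some random walk has a spectral gap and its steps almost commute, then the group is incoherent.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the following property.

\begin{definition}
A group is \emph{coherent} if each of its finitely generated subgroups has a finite presentation, and \emph{incoherent} otherwise.
\end{definition}

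Fundamental groups of manifolds of dimension at most three are coherent \cite{Scott}. Kapovich and Potyagailo \cite{KP} and Bowditch and Mess \cite{BM} found incoherent groups acting discretely on $\HH^4$, and coherence is now expected to be a low-dimensional phenomenon in negative curvature \cite{Wise}. The basic test of this expectation is the following.

\begin{question}\label{q:main}
Let $M$ be a complete manifold of finite volume, pinched negative curvature and dimension at least four. Must $\pi_1(M)$ be incoherent?
\end{question}

A positive answer was predicted for hyperbolic manifolds by Kapovich, Potyagailo and Vinberg \cite{KPV}, and for locally symmetric spaces by Kapovich \cite{Kapovich}. Those papers verify it for large families of lattices, and further examples are in \cite{Py}. The earlier arguments known to us all use additional structure, such as totally geodesic submanifolds or holomorphic maps, which leads to a homomorphism from a subgroup onto $\ZZ$. The same is true of the general criteria for incoherence. That of Kropholler and Walsh \cite{KW}, which abstracts the Bowditch--Mess example, needs a normal subgroup and excessive homology. That of Fisher, Linton and S\'anchez-Peralta \cite{FLS}, which builds on Kielak's fibering theorem \cite{Kielak}, needs the group to be virtually RFRS. Nothing of this kind is available for an arbitrary negatively curved manifold.

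We answer Question \ref{q:main} when the dimension is large compared with the pinching.

\begin{thmpinched}
There is an absolute constant $C$ with the following property. If $M$ is a complete $n$-manifold of finite volume with sectional curvature in $[-b^2,-1]$, and $n\geq Cb^4$, then $\pi_1(M)$ is incoherent.
\end{thmpinched}

In fact $M$ has a cover with finitely generated fundamental group and infinite second Betti number. Much less than finite volume is needed. Write $\lambda_0$ for the bottom of the $L^2$-spectrum of the Laplacian.

\begin{thmspec}
There is an absolute constant $C$ with the following property. Let $X$ be a Gromov hyperbolic Hadamard $n$-manifold with sectional curvature in $[-1,0]$. If $\Gamma$ is a coherent discrete group of isometries of $X$, then
\[\lambda_0(\Gamma\backslash X)\geq\lambda_0(X)-Cn^{1.98}.\]
\end{thmspec}

For fixed pinching, $\lambda_0(X)$ has order $n^2$, so the loss is of lower order.

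\begin{corklein}
The critical exponent of a torsion-free coherent discrete subgroup of $\mathrm{Isom}(\HH^n)$ is at most $(n-1)/2+Cn^{0.99}$, where $C$ is an absolute constant.
\end{corklein}

The leading term is sharp, since a parabolic group $\ZZ^{n-1}$ has critical exponent $(n-1)/2$. Positive lower bounds on $\lambda_0$ were obtained for classical Schottky groups by Phillips and Sarnak \cite{PS}, and for free groups and hyperbolic $3$-manifold groups acting on $\HH^n$, with $n\geq4$ even, by Bowen \cite{BowenCheeger}.

Two examples explain the method. The first is $F_2\times F_2$. Its generators commute in pairs, and the resulting squares are numerous enough to make the Euler characteristic positive. A hyperbolic group has no such subgroup, but it can contain a lattice in one of Bourdon's buildings \cite{Bourdon}, where right-angled pentagons take the place of squares. If enough pentagons meet along each edge, the Euler characteristic is again positive, and the lattice is incoherent.

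The second is a walk on $\HH^n$ with Gaussian steps of length about $n^{-1/2}$. These steps are long enough to produce a definite spectral gap. Yet a parallelogram spanned by two of them fails to close by only about $n^{-3/2}$, whereas each coordinate of a step fluctuates by $n^{-1}$. Statistically, therefore, the steps commute.

Our criterion says that a walk of the second kind forces a subgroup of the first kind. In Section \ref{sec:walks} we define the \emph{defect} $\xi(P)$ of a walk $P$, which measures the failure of its steps to commute. An action is \emph{exponentially proper} if the number of group elements moving a base point by at most $R$ is bounded by an exponential function of $R$.

\begin{thmwalk}
There is an absolute constant $c>0$ with the following property. Let $\Gamma$ act exponentially properly on a geodesic hyperbolic space. If some walk $P$ over $\Gamma$ satisfies $\xi(P)<c(1-\|P\|)^2$, then $\Gamma$ is incoherent.
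\end{thmwalk}

The proof produces a quasi-isometrically embedded, virtually special subgroup of dimension two and positive Euler characteristic, to which \cite{FLS} applies. It uses no finite quotient of $\Gamma$. Building subgroups from equidistributed local pieces is familiar from the work of Bowen on free groups \cite{BowenFree} and of Kahn and Markovi\'c on surface groups \cite{KM}. Here the pieces must branch enough to change the sign of the Euler characteristic.

Section \ref{sec:background} collects background. In Section \ref{sec:pentagons} we construct the subgroup from a measure on pentagons, and in Section \ref{sec:walks} we deduce Theorem \ref{thm:walk}. Section \ref{sec:manifolds} studies the Gaussian walk on a Hadamard manifold and proves Theorem \ref{thm:pinched}. Theorem \ref{thm:spectral} and Corollary \ref{cor:kleinian} are proved in Section \ref{sec:spectral}.

\section{Background on incoherence and hyperbolicity}\label{sec:background}

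By a \emph{pentagon complex} we mean a finite $2$-complex whose faces are pentagons and whose vertex links are simple bipartite graphs. Making each face a regular right-angled hyperbolic pentagon gives a locally $\mathrm{CAT}(-1)$ metric. So each component is aspherical, with torsion-free hyperbolic fundamental group. Cutting each face into five squares gives a nonpositively curved square complex.

\begin{theorem}[\cite{AgolFiber,AgolHaken,HW}]\label{thm:agol}
Let $H$ be the fundamental group of a compact nonpositively curved cube complex. If $H$ is hyperbolic, then it is virtually special and virtually RFRS, and its quasiconvex subgroups are separable.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.6]{FLS}}]\label{thm:fls}
Let $H$ be a finitely generated virtually RFRS group with $\mathrm{cd}_\QQ(H)\leq2$. If $b_2^{(2)}(H)>0$, then $H$ has a finitely generated subgroup whose second rational Betti number is infinite. In particular, $H$ is incoherent.
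\end{theorem}

\begin{cor}\label{cor:faces}
If a connected pentagon complex $Y$ has more faces than edges, then $H=\pi_1(Y)$ satisfies the conclusion of Theorem \ref{thm:fls}.
\end{cor}

\begin{proof}
We have $\chi(Y)\geq2$, so $H$ is nontrivial and hence infinite. Thus $b_2^{(2)}(H)=\chi(Y)+b_1^{(2)}(H)>0$. Apply Theorems \ref{thm:agol} and \ref{thm:fls}.
\end{proof}

Until the end of Section \ref{sec:walks}, the group $\Gamma$ acts isometrically on a geodesic space $X$ which is $\delta$-hyperbolic in the sense of the four-point condition. We assume that the action is exponentially proper: for some $o\in X$ and $A,h>0$,
\begin{equation}\label{eq:growth}
\#\{g\in\Gamma: d(o,go)\leq R\}\leq Ae^{hR}\qquad\text{for all }R\geq0 .
\end{equation}

\begin{definition}
A \emph{pentagon subgroup} of $\Gamma$ is a subgroup $H\cong\pi_1(Y)$, with $Y$ as in Corollary \ref{cor:faces}, whose orbit map to $X$ is a quasi-isometric embedding.
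\end{definition}

A group with a pentagon subgroup is incoherent. To recognize one we need a local-to-global principle whose hypothesis involves only one scale.

\begin{lemma}\label{lem:local}
Given $\delta,\Lambda,\sigma>0$, the following holds for all large integers $L$. Let $(x_j)$ be a sequence in $X$ with $d(x_j,x_{j+1})\leq\Lambda$, such that $d(x_j,x_k)\geq\sigma L$ whenever $L\leq k-j\leq2L$. Then $(x_j)$ is a quasi-geodesic, with constants depending only on $\delta,\Lambda,\sigma,L$.
\end{lemma}

\begin{proof}
First let $f$ be a $\Lambda$-Lipschitz map from $[0,T]$, $T\geq1$, to an $\RR$-tree, with $d(f(s),f(t))\geq\sigma$ for $1\leq t-s\leq2$.

We claim that $f(s)\neq f(t)$ whenever $t-s\geq1$. Otherwise take a counterexample with $t-s$ least, so that $t-s>2$. By minimality $f$ avoids $f(s)$ on $(s,t)$. For small $\epsilon$, the arcs from $f(s)$ to $f(s+\epsilon)$ and to $f(t-\epsilon)$ then share an initial segment. This gives a shorter counterexample, proving the claim.

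Thus every excursion of $f$ from the arc $I=[f(0),f(T)]$ lasts less than one unit of time, and $f$ stays within $\Lambda$ of $I$. Cut $I$ at points $p_0,\dots,p_m$ into $m\leq|I|/\sigma+1$ pieces shorter than $\sigma$. Let $t_k$ be the first time at which $f$ visits $p_k$. Suppose that $t_{k+1}>t_k+2$. On $[t_k+1,t_{k+1}]$ the path avoids $p_k$, and at some time in $[t_k+1,t_k+2]$ it lies on $I$. It then lies between $p_k$ and $p_{k+1}$, contrary to the hypothesis. So $t_{k+1}\leq t_k+2$. Also $T-t_m<1$. Hence $|I|\geq\sigma(T-3)/2$.

Choose an integer $K$ with $\sigma(K-3)/2\geq2\Lambda+2$. For $T=2K$ we obtain
\[d(f(0),f(2K))\geq\max\{d(f(0),f(K)),d(f(K),f(2K))\}+2 .\]
Rescaling $\delta$-hyperbolic spaces by $1/L$ and taking an ultralimit as $L\to\infty$ gives an $\RR$-tree. So, for all large $L$, the points $y_k=x_{j+kKL}$ satisfy
\[d(y_{k-1},y_{k+1})\geq\max\{d(y_{k-1},y_k),d(y_k,y_{k+1})\}+L+2\delta .\]
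As in \cite{Delzant}, the four-point condition now gives $d(y_0,y_{k+1})\geq d(y_0,y_k)+L$ for $k\geq1$, by induction.
\end{proof}

\section{Incoherence from pentagons}\label{sec:pentagons}

Let $V$ be a finite set and put $\widetilde V=\Gamma\times V$. A \emph{finite walk} is a symmetric $\Gamma$-invariant stochastic matrix $P$ on $\widetilde V$, with rational entries and finitely supported rows.

An \emph{arrow} from $u\in V$ to $v\in V$ is a triple $(u,g,v)$ with \emph{label} $g\in\Gamma\sqcup\{*\}$. It is \emph{real} if $g\in\Gamma$ and \emph{blank} otherwise. The \emph{law} of a finite walk $P$ is the probability measure
\[\mu(u,g,v)=P((1,u),(g,v))/|V|\]
on real arrows. For measures $\mu,\mu'$ on arrows, define a measure on composable pairs by $(\mu\bullet\mu')(e,e')=|V|\mu(e)\mu'(e')$.

A \emph{pentagon} is a cycle of arrows $(e_i)_{i\in\ZZ/5}$, with $e_i$ running from $v_{i-1}$ to $v_i$. It is \emph{real} if all its sides are real and their labels satisfy $g_1\cdots g_5=1$. For a measure $w$ on pentagons, $w_i$ and $w_{i,i+1}$ denote its marginals on $e_i$ and on $(e_i,e_{i+1})$.

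\begin{theorem}\label{thm:pentagon}
There is an absolute constant $\rho\in(0,1)$ with the following property. Let $P_1,\dots,P_5$ be finite walks on $\widetilde V$ with laws $\mu_1,\dots,\mu_5$. Suppose that
\begin{enumerate}
\item some function $\psi\colon\widetilde V\to(0,\infty)$ satisfies $P_i\psi\leq\rho\psi$ for all $i$;
\item some rational measure $w$ on real pentagons has mass at least $1/2$ and satisfies $w_{i,i+1}\leq\mu_i\bullet\mu_{i+1}$ for all $i$.
\end{enumerate}
Then $\Gamma$ has a pentagon subgroup.
\end{theorem}

The proof takes the rest of this section. We use blank arrows to turn the inequalities in (2) into equalities, and assemble the pentagons into a finite quotient of a very thick building. We then map a building of fixed thickness to it at random, and keep the real part.

\subsection{A finite quotient of a building}

Let $\iota$ be the uniform probability measure on blank arrows, and put $\hat\mu_i=\frac15\mu_i+\frac45\iota$.

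\begin{lemma}\label{lem:complete}
There is a finitely supported rational probability measure $\hat w$ on pentagons such that
\begin{enumerate}
\item $\hat w_{i,i+1}=\hat\mu_i\bullet\hat\mu_{i+1}$ for all $i$;
\item the real pentagons have measure at least $1/50$, and every other pentagon in the support has at most two real sides;
\item given any blank value of $e_{i-1}$, the conditional probability of a pair of real arrows $(e_i,e_{i+1})$ is at most $\frac1{20}|V|^2\mu_i(e_i)\mu_{i+1}(e_{i+1})$. The same holds given any blank value of $e_{i+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m\leq1$ be the mass of $w$. Put $\ell_i=\mu_i\bullet\mu_{i+1}-w_{i,i+1}$, a measure on sides $i$ and $i+1$, and put $\alpha_i=3\mu_i+w_i$, a measure on side $i$. Write $[\,\cdot\,]$ for the extension to pentagons in which all other sides are blank and all other vertices are independent and uniform. Define
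\[25\,\hat w=w+\sum_i[\ell_i]+\sum_i[\alpha_i]+(5-m)[\emptyset].\]
Property (2) is clear.

For (1), consider the marginal of $25\hat w$ on $(e_i,e_{i+1})$. When both arrows are real it is $w_{i,i+1}+\ell_i=\mu_i\bullet\mu_{i+1}$. When only $e_i$ is real, the terms $[\ell_{i-1}]$ and $[\alpha_i]$ contribute $(\mu_i-w_i+\alpha_i)\bullet\iota=4\mu_i\bullet\iota$. The case where only $e_{i+1}$ is real is symmetric. Suppose that both are blank. By the computation just made, $[\ell_{i-2}]+[\alpha_{i-1}]$ has marginal $4\mu_{i-1}$ on side $i-1$, so it contributes $4\,\iota\bullet\iota$. So does $[\ell_{i+2}]+[\alpha_{i+2}]$. The remaining terms $[\alpha_{i+3}]$ and $(5-m)[\emptyset]$ together contribute $8\,\iota\bullet\iota$. This proves (1).

In (3) only $[\ell_i]$ contributes, and the conditional probability is at most $\frac1{25}\ell_i(e_i,e_{i+1})|V|^{-1}$ divided by $\frac45|V|^{-2}$.
\end{proof}

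The next proof adapts Wilson's device for reducing the index of a design \cite{Wilson}, and then removes holonomy along walls as Haglund does in \cite{Haglund}.

\begin{lemma}\label{lem:building}
There are a finite set $\Omega$, a map $F\mapsto(e_i(F))$ from $\Omega$ to pentagons, and actions on $\Omega$ of finite cyclic groups $A_1,\dots,A_5$, such that
\begin{enumerate}
\item the actions of $A_i$ and $A_{i+1}$ commute;
\item the uniform measure on $\Omega$ maps to $\hat w$;
\item $e_i$ is constant on each $A_i$-orbit, and the uniform measure on the orbit maps to $\hat w$ conditioned on that value of $e_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sufficiently divisible integer $N$, replace each arrow $e$ in position $i$ by $N|V|\hat\mu_i(e)$ copies. Then $N$ copies start, and $N$ copies end, at each point of $V$. Sample a pentagon from $\hat w$ and choose copies of its sides independently and uniformly. By Lemma \ref{lem:complete}(1), every composable pair of copies in positions $i,i+1$ has probability $1/(N^2|V|)$. Clearing denominators, we obtain a finite list $\Omega_0$ of pentagons of copies in which each such pair occurs the same number $\lambda$ of times. Choose maps $j_i\colon\Omega_0\to\ZZ/\lambda$ which enumerate the occurrences of each pair in positions $i,i+1$.

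Let
\[E=\{s\in(\ZZ/\lambda)^5: s_4=s_1+s_2,\ s_5=s_2+s_3\}.\]
The columns of this linear system are $(1,0),(1,1),(0,1),(-1,0),(0,-1)$, and cyclically consecutive columns have determinant $1$. So any three cyclically consecutive coordinates parametrize $E$.

Form a complex $U$ with vertex set $V\times\ZZ/5$. Its edges of type $i$ are the triples $(\epsilon,a,a')$, where $a,a'\in\ZZ/\lambda$ and $\epsilon$ is a copy in position $i$. If $\epsilon$ runs from $u$ to $v$, this edge joins $(u,i-1)$ to $(v,i)$. The faces are the pairs $(\theta,s)\in\Omega_0\times E$, and side $i$ of such a face is
\[(\theta_i,\ s_i,\ s_{i+1}+j_i(\theta)).\]
Two adjacent edges of types $i$ and $i+1$ lie on exactly one face. Indeed, they determine $\theta_i$, $\theta_{i+1}$ and $j_i(\theta)$, hence $\theta$, and then $s_i,s_{i+1},s_{i+2}$. So $U$ is a pentagon complex with all links $K_{D,D}$, where $D=N\lambda^2$. It is connected because of the blank arrows. Each $\theta$ with $\theta_i=\epsilon$ accounts for exactly $\lambda$ faces on the edge $(\epsilon,a,a')$. Hence the faces of $U$ are distributed as in (2), and the faces on an edge as in (3). These properties pass to finite covers.

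A \emph{wall} of type $i$ is a component of the union of the edges of type $i$. Two such edges at a vertex make an angle $\pi$, so walls are locally convex. There is a natural bijection between the $D$ faces on one of these two edges and the $D$ faces on the other: match faces which share their second edge at the vertex. This gives a homomorphism from the fundamental group of the wall to the symmetric group on $D$ letters. Its kernel is quasiconvex in $\pi_1(U)$, hence separable by Theorem \ref{thm:agol}. After passing to a finite regular cover of $U$, all these homomorphisms are therefore trivial.

Let $\Omega$ be the set of faces of this cover. We can now choose maps $c_i\colon\Omega\to\ZZ/D$ which enumerate the faces on each edge of type $i$ and are constant on the faces on each edge of type $i\pm1$. Let $a\in A_i=\ZZ/D$ send a face to the face with the same side $i$ and with $c_i$ increased by $a$. The faces at a vertex between types $i$ and $i+1$ are parametrized by $(c_i,c_{i+1})$, which gives (1).
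\end{proof}

Define contractions $\Pi_i$ and $T_i$ of $\ell^2(\Omega\times\Gamma)$ as follows. The projection $\Pi_i$ averages over $A_i$ in the first coordinate. If $e_i(F)$ is real with label $g$, then $T_if(F,\gamma)=f(F,\gamma g)$. If it is blank, then $T_if(F,\gamma)=0$. By Lemma \ref{lem:building}, $\Pi_i$ commutes with $T_i$, $T_i^*$ and $\Pi_{i\pm1}$.

\begin{lemma}\label{lem:norms}
We have $\|\Pi_{i-1}T_i\Pi_{i+1}\|\leq\rho/5$ and $\|\Pi_{i-1}T_iT_{i+1}\Pi_{i+2}\|\leq\rho$.
\end{lemma}

\begin{proof}
We use the Schur test: a matrix $T$ with nonnegative entries has norm at most $a$ if $Tf\leq af'$ and $T^*f'\leq af$ for some positive functions $f,f'$.

Put $\psi_j(F,\gamma)=\psi(\gamma,v_j(F))$. This function is fixed by $\Pi_j$ and $\Pi_{j+1}$. By Lemmas \ref{lem:complete}(1) and \ref{lem:building}(3),
\[\Pi_{i-1}T_i\psi_i(F,\gamma)=\tfrac15P_i\psi(\gamma,v_{i-1}(F))\leq\tfrac\rho5\,\psi_{i-1}(F,\gamma).\]
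Since $P_i$ is symmetric, we also have $\Pi_{i+1}T_i^*\psi_{i-1}\leq\frac\rho5\psi_i$. This gives the first bound.

For the second, write $T_iT_{i+1}=T'+T''$, where $T'$ is supported on real pentagons and $T''$ on the others. In a real pentagon $g_ig_{i+1}=g_{i-1}^{-1}g_{i+3}^{-1}g_{i+2}^{-1}$. So $\Pi_{i-1}T'\Pi_{i+2}$ is bounded entrywise by
\[\Pi_{i-1}T_{i-1}^*T_{i+3}^*T_{i+2}^*\Pi_{i+2}=T_{i-1}^*\,(\Pi_{i+2}T_{i+3}\Pi_{i+4})^*\,T_{i+2}^*,\]
which has norm at most $\rho/5$. A pentagon contributing to $T''$ has blank sides $i-1$ and $i+2$. By Lemma \ref{lem:complete}(3), the Schur test with $\psi_{i+1}$ and $\psi_{i-1}$ gives $\|\Pi_{i-1}T''\Pi_{i+2}\|\leq\rho^2/20$.
\end{proof}

\subsection{A random complex of bounded thickness}

Let $W$ be the graph product over a $5$-cycle of groups $W_i\cong(\ZZ/2)^8$, so that $W_i$ commutes with $W_{i\pm1}$. We call a nontrivial element of $W_i$ a \emph{letter of type $i$}, and we fix one such letter $b_i$. By the normal form theorem for graph products \cite{Green}, the centralizer of $b_i$ is $\langle W_{i-1},W_i,W_{i+1}\rangle$.

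The group $W$ is a right-angled Coxeter group on $40$ generators, so it embeds in $GL_{40}(\ZZ)$. Given $L\geq1$, reduce modulo an integer of size exponential in $L$, and take the product with the map $W\to\prod_iW_i$. This gives a finite quotient $Q$ of $W$ with the following properties:
\begin{itemize}
\item distinct products of at most $4L$ letters have distinct images in $Q$;
\item the retractions $W\to W_i$ factor through maps $p_i\colon Q\to W_i$;
\item $|Q|\leq C_0^L$, where $C_0$ is an absolute constant.
\end{itemize}

For each $i$ and each $\omega\in Q$, choose a function $f_{i,\omega}\colon W_i\to A_i$, with all values of all these functions independent and uniform. Let $s\in W_i$ act on $Q\times\Omega$ by
\begin{equation}\label{eq:action}
(g,F)\,s=\Bigl(gs,\ F\cdot\bigl(f_{i,\omega}(p_i(gs))-f_{i,\omega}(p_i(g))\bigr)\Bigr),\qquad\omega=gb_ig^{-1}.
\end{equation}
Multiplying $g$ on the right by $W_{i-1}$, $W_i$ or $W_{i+1}$ does not change $\omega$, and multiplying by $W_{i\pm1}$ does not change $p_i(g)$. With Lemma \ref{lem:building}(1), this shows that \eqref{eq:action} defines an action of $W$. Each $W_i\times W_{i+1}$ acts freely.

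Let $Y^+$ be the pentagon complex whose faces are the points of $Q\times\Omega$, whose edges of type $i$ are the $W_i$-orbits, and whose vertices are the orbits of the groups $W_i\times W_{i+1}$. Its links are $K_{256,256}$. The face $(g,F)$ carries the pentagon $(e_i(F))$, and each edge carries a well-defined arrow. Let $Y\subset Y^+$ consist of the vertices, the real edges and the real faces.

The complex $Y$ has at least $|Q||\Omega|/50$ faces and at most $5|Q||\Omega|/256$ edges. As $5/256<1/50$, some component $Y_0$ has more faces than edges. Reading labels along loops gives a homomorphism $\pi_1(Y_0)\to\Gamma$. It remains to make this a quasi-isometric embedding.

Call an edge path in $Y^+$ \emph{taut} if it does not backtrack and never runs along three consecutive sides of a face. A face with three real sides is real. Hence geodesics in the $1$-skeleton of $\widetilde Y_0$ project to taut paths.

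We record a taut path by moving a face along it. Start with a face containing the first edge. At each later vertex, if the next edge is a side of the current face, keep the face. Otherwise, of the two types at this vertex, let $t$ be the one which the next edge does not have. There is a unique letter of type $t$ moving the current face to one that contains the next edge, and we apply it. The \emph{itinerary} consists of the type and direction of the first edge, and the instruction (``keep'' or a letter) at each interior vertex. The itinerary and the initial face determine the path.

There are at most $10\cdot512^\ell$ itineraries of length $\ell$. Tautness excludes two consecutive instructions ``keep'', so an itinerary has $k\geq\ell/2-1$ letters. Give each letter a \emph{state} $(t,\pm)$, where $t$ is its type and the path next runs along side $t\pm1$. From state $(t,+)$ the path runs along side $t+1$, and possibly side $t+2$, before the next letter. The four possibilities are listed below, with operators that we use shortly.
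\begin{equation}\label{eq:table}
\begin{array}{c|c}
\text{next state}&\text{operator}\\ \hline
(t+1,+)&\Pi_tT_{t+1}\Pi_{t+1}\\
(t+2,-)&\Pi_tT_{t+1}\Pi_{t+2}\\
(t+2,+)&\Pi_tT_{t+1}T_{t+2}\Pi_{t+2}\\
(t+3,-)&\Pi_tT_{t+1}T_{t+2}\Pi_{t+3}
\end{array}
\end{equation}
The table for $(t,-)$ is the mirror image, with $T_{t-j}^*$ in place of $T_{t+j}$.

\begin{lemma}\label{lem:probability}
Fix a face $(g,F)\in Q\times\Omega$, an itinerary of length $\ell\leq2L$ with no two consecutive instructions ``keep'', and a finite set $B\subset\Gamma$. The probability that the resulting path lies in $Y$ and has label in $B$ is at most $\rho^{\ell/4-2}\sqrt{|\Omega||B|}$.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_k$ be the letters, with types $t_1,\dots,t_k$. By \eqref{eq:table}, after a state $(t,+)$ the states alternate between $(t+1,+)$ and $(t-1,-)$ until a letter of type $t\pm2$ occurs. The mirror statement holds after $(t,-)$. So between any two letters of type $t$ there is one of type $t\pm2$. This means that $s_1\cdots s_k$ is a reduced word in $W$.

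If $j<j'$ and $t_j=t_{j'}=t$, then the reduced word $s_j\cdots s_{j'-1}$ contains a letter of type $t\pm2$, so it does not centralize $b_t$. Hence the pairs
\[\bigl(t_j,\ (s_1\cdots s_{j-1})\,b_{t_j}\,(s_1\cdots s_{j-1})^{-1}\bigr)\]
are distinct, and they remain distinct in $Q$. The $k$ letters therefore use $k$ different functions $f_{i,\omega}$ in \eqref{eq:action}. So they move the $\Omega$-coordinate by independent uniform elements of $A_{t_1},\dots,A_{t_k}$.

It follows that the probability in question equals $(T1_{\Omega\times B})(F,1)$. Here $T$ is the product, in the order of the itinerary, of $T_i$ or $T_i^*$ for each edge of type $i$ crossed forwards or backwards, and of $\Pi_t$ for each letter of type $t$. Since $\Pi_t^2=\Pi_t$, the operator $T$ is a product of $k-1$ operators from \eqref{eq:table} or its mirror image, with a contraction at each end.

The last three operators in \eqref{eq:table} have norm at most $\rho$ by Lemma \ref{lem:norms}; for the third, commute $T_{t+2}$ with $\Pi_{t+2}$. If the first occurs twice in succession, we get
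\[\Pi_tT_{t+1}\Pi_{t+1}T_{t+2}\Pi_{t+2}=\Pi_{t+1}(\Pi_tT_{t+1}\Pi_{t+2})T_{t+2},\]
which also has norm at most $\rho$. The mirror cases follow from the adjoints of the same estimates. So $\|T\|\leq\rho^{\lfloor(k-1)/2\rfloor}\leq\rho^{\ell/4-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pentagon}]
Define $\rho$ by $2^{20}C_0\rho^{1/4}=1$. By \eqref{eq:growth}, there is $\sigma>0$ such that $B_L=\{g:d(o,go)<\sigma L\}$ has at most $A4^L$ elements for every $L$. Sum Lemma \ref{lem:probability} over initial faces and itineraries. The probability that $Y$ contains a taut path with length in $[L,2L]$ and label in $B_L$ is at most
\[(L+1)\cdot C_0^L|\Omega|\cdot10\cdot512^{2L}\cdot\rho^{L/4-2}\cdot2^L\sqrt{A|\Omega|}.\]
This is a constant times $(L+1)2^{-L}$, because $\Omega$ does not depend on $L$. So for all large $L$ some choice of the $f_{i,\omega}$ produces no such path.

Let $\Lambda$ bound $d(o,go)$ over the finitely many labels $g$ which occur. It too is independent of $L$, so we may take $L$ large enough for Lemma \ref{lem:local}. The labels define an equivariant map from the vertices of $\widetilde Y_0$ to $\Gamma o$. By that lemma, it sends geodesics to uniform quasi-geodesics. Thus it is a quasi-isometric embedding, and $\pi_1(Y_0)\to\Gamma$ has finite kernel. Since $\pi_1(Y_0)$ is torsion-free, the kernel is trivial.
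\end{proof}

\section{Incoherence from almost commuting walks}\label{sec:walks}

Let $S$ be a standard probability space, and give $\widetilde S=\Gamma\times S$ the product with counting measure. The \emph{mass} of a $\Gamma$-invariant measure on $\widetilde S^j$ is the measure of a fundamental domain.

\begin{definition}
A \emph{walk} over $\Gamma$ is an operator $Pf(x)=\int k(x,y)f(y)\,dy$ on $L^2(\widetilde S)$, where $k\geq0$ is symmetric and $\Gamma$-invariant and $\int k(x,y)\,dy=1$. Its \emph{path measure} is $k(x,y)k(y,z)\,dx\,dy\,dz$, which has mass one.

The \emph{corner at $x_i$} of a measure on quadruples $(x_i)_{i\in\ZZ/4}$ is its marginal on $(x_{i-1},x_i,x_{i+1})$. A \emph{square measure} for $P$ is a $\Gamma$-invariant measure on $\widetilde S^4$ each of whose four corners is at most the path measure. The \emph{defect} $\xi(P)$ is one minus the supremum of the masses of square measures.
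\end{definition}

When $S$ is a point, $P$ is an ordinary symmetric random walk on $\Gamma$. A small defect then means that two random steps $a,b$ can usually be rewritten as $ab=b'a'$, in such a way that any two adjacent sides of this square are nearly independent steps.

\begin{theorem}\label{thm:walk}
There is an absolute constant $c>0$ such that, if a walk $P$ over $\Gamma$ satisfies $\xi(P)<c(1-\|P\|)^2$, then $\Gamma$ has a pentagon subgroup. In particular, $\Gamma$ is incoherent.
\end{theorem}

\begin{proof}
We first reduce to a finite walk. Replacing $S$ by $S\times[0,1]$ increases neither the norm nor the defect, so we may assume that $S=[0,1]$. Average $k$ over a partition $V$ of $S$ into equal dyadic intervals. This does not increase the norm, and the averaged kernels converge to $k$ in $L^1$ modulo $\Gamma$. Round the resulting matrix down to a symmetric invariant rational matrix with finitely supported rows, and put the small deficits on the diagonal. We obtain a finite walk whose norm is at most slightly larger than $\|P\|$. Its path measure $\cM$ is as close as we like, in total variation, to the image of the original one.

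Push a square measure forward to $\widetilde V^4$, and let $w^{(i)}$ be its corners. Multiply it by $\prod_i\min\{1,\cM/w^{(i)}\}$ and round down to rational values. The result is a square measure for the finite walk, and the loss of mass is arbitrarily small. So we may assume that $P$ is a finite walk with a rational square measure of mass $1-\xi$, where $\xi<c(1-\|P\|)^2$.

Next we enlarge the squares. We describe measures by their densities with respect to $|V|^{-1}$ times counting measure. An \emph{$(a,b)$-rectangle} is an invariant measure $w(x_0,x_1,y_1,y_0)$ whose corner at $x_0$ is at most $P^b(y_0,x_0)P^a(x_0,x_1)$, with the corresponding bounds at the other three corners. Its \emph{loss} is one minus its mass. Given an $(a,b)$-rectangle $w$ and an $(a',b)$-rectangle $w'$, consider
\begin{equation}\label{eq:glue}
w(x_0,x_1,y_1,y_0)\,w'(x_1,x_2,y_2,y_1)\,/\,P^b(x_1,y_1),
\end{equation}
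with $0/0=0$. Summing over $y_2$ and then $y_1$ gives at most
\begin{equation}\label{eq:path}
P^b(y_0,x_0)\,P^a(x_0,x_1)\,P^{a'}(x_1,x_2),
\end{equation}
and there are three mirror images of this bound. So forgetting $x_1$ and $y_1$ gives an $(a+a',b)$-rectangle. The marginals of $w$ and $w'$ on $(x_1,y_1)$ have the form $fP^b$ and $f'P^b$ with $0\leq f,f'\leq1$, and that of \eqref{eq:glue} is $ff'P^b$. As $ff'\geq f+f'-1$, the new loss is at most the sum of the old ones. Gluing in both directions produces an $(m,m)$-rectangle of loss at most $m^2\xi$, for every $m$.

Glue two of these by \eqref{eq:glue}, and forget only $y_1$. A $\Gamma$-orbit of quintuples $(x_0,x_1,x_2,y_2,y_0)$ is the same thing as a real pentagon. So we have a rational measure on real pentagons, of mass at least $1-2m^2\xi$. By \eqref{eq:path} and its mirror images, it satisfies the corner bounds of Theorem \ref{thm:pentagon} for the walks $P^m,P^m,P^m,P^{2m},P^m$.

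Finally, put $r=(1+\|P\|)/2<1$. For a strictly positive $f\in\ell^2(\widetilde V)$, the function $\psi=\sum_{j\geq0}r^{-j}P^jf$ is positive and satisfies $P\psi\leq r\psi$. We can choose $m$ with $r^m\leq\rho$ and $m\leq C/(1-\|P\|)$, where $C$ is absolute. If $c=1/(4C^2)$, then $2m^2\xi\leq1/2$, and Theorem \ref{thm:pentagon} applies.
\end{proof}

The exponent $2$ cannot be lowered. Consider the walk on $F_2$ which takes a simple random step with probability $t\leq1/2$ and otherwise stays still. Then $1-\|P\|$ is proportional to $t$, and degenerate squares show that $\xi(P)\leq t^2$.

\section{Incoherence of manifolds of finite volume}\label{sec:manifolds}

From now on $X$ is a Gromov hyperbolic Hadamard $n$-manifold with sectional curvature in $[-1,0]$, and $\Gamma$ is a discrete group of isometries. The letter $C$, and all implied constants, are absolute and may change from line to line. In particular, they do not depend on $n$.

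Volume comparison gives \eqref{eq:growth}, and $\lambda_0(X)\leq n^2/4$ by \cite{Cheng}. Up to a null set, $X$ is the product of $\Gamma$ with a fundamental domain. Invariant functions are always integrated modulo $\Gamma$. If $\Gamma$ has torsion, $\lambda_0(\Gamma\backslash X)$ is defined by Rayleigh quotients of invariant functions.

Fix $0<\tau\leq1/(4\sqrt n)$ and put
\[Pf(x)=\EE f(\exp_x\tau Z),\]
where $Z$ is a standard Gaussian vector in $T_xX$. Since the geodesic flow preserves Liouville measure, $P$ has a symmetric kernel $p(x,y)$. This kernel is positive, and is bounded by a Gaussian in $d(x,y)$ because $\exp_x$ expands volume. Let $\cM=p(x,y)p(y,z)\,dx\,dy\,dz$. We write $\|P\|$ for the norm on $L^2(X)$, and $r$ for the norm on $L^2(\Gamma\backslash X)$.

\begin{lemma}\label{lem:gap}
Put $y=\tau^2\lambda_0(X)$. Then
\[r\geq1-\tfrac12\tau^2\lambda_0(\Gamma\backslash X),\qquad\|P\|^2\leq\frac{1+Cn\tau^2y}{1+y}.\]
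\end{lemma}

\begin{proof}
For a smooth invariant function $f$ with cocompact support, Cauchy--Schwarz along geodesics and the invariance of Liouville measure give
\[\langle(1-P)f,f\rangle=\tfrac12\int\EE\,(f(\exp_x\tau Z)-f(x))^2\,dx\leq\tfrac12\tau^2\|\nabla f\|^2 .\]
This proves the first bound.

Now let $f\in H^1(X)$ be bounded and $C^1$, with bounded gradient. Let $u\in T_xX$ be a unit vector and put $v=\tau Z$. Along the geodesic $\exp_x(tv)$, let $J$ and $J_0$ be the Jacobi fields with $(J,J')(0)=(u,0)$ and $(J_0,J_0')(0)=(0,u)$. Then $d(Pf)(u)=\EE\,df(J(1))$. Gaussian integration by parts gives
\[\tau\,\EE\,df(J_0(1))=\EE\bigl[f(\exp_xv)\langle Z,u\rangle\bigr]\leq\bigl(P(f^2)-(Pf)^2\bigr)^{1/2}(x).\]
The Jacobi equation gives $|J(1)-J_0(1)|\leq2(\cosh|v|-1)$, and the root mean square $\epsilon$ of the right side is at most $Cn\tau^2$. So replacing $J$ by $J_0$ causes an error of at most $\epsilon\,(P|\nabla f|^2)^{1/2}(x)$. Taking $L^2$-norms,
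\[\tau\|\nabla Pf\|\leq(\|f\|^2-\|Pf\|^2)^{1/2}+\epsilon\tau\|\nabla f\| .\]

Apply this to the functions $P^jf$, where $f$ is smooth and compactly supported and $a=\|Pf\|/\|f\|>0$. As $P$ is self-adjoint, $\|P^{j+1}f\|\geq a\|P^jf\|$ for all $j$. So $u_j=\tau\|\nabla P^jf\|/\|P^jf\|$ satisfies $au_{j+1}\leq\sqrt{1-a^2}+\epsilon u_j$. Therefore $(a-\epsilon)\inf_ju_j\leq\sqrt{1-a^2}$. Since $u_j^2\geq y$, we get $a^2(1+y)\leq1+2\epsilon y$ if $a\geq\epsilon$, and this inequality is trivial if $a<\epsilon$. Take the supremum over $f$.
\end{proof}

To estimate the defect we compare small parallelograms with Euclidean ones. For $v,w\in T_xX$, let $\cT_v$ be parallel transport along $\exp_x(tv)$, $0\leq t\leq1$, and put
\[\Phi(v,w)=\exp_x^{-1}\bigl(\exp_{\exp_xv}\cT_vw\bigr).\]

\begin{lemma}\label{lem:exp}
If $s=|v|+|w|\leq1$, then $|d\Phi_{(v,w)}(\dot v,\dot w)-\dot v-\dot w|\leq Cs^2(|\dot v|+|\dot w|)$.
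\end{lemma}

\begin{proof}
Assume that $|\dot v|+|\dot w|=1$. By polarization, the curvature tensor is bounded on unit vectors by an absolute constant. On a geodesic of length at most $s$, parametrized by $[0,1]$, a Jacobi field therefore satisfies
\[J(1)=J(0)+J'(0)+O(s^2)(|J(0)|+|J'(0)|)\]
in a parallel frame. So $x'=\exp_xv$ moves with velocity $\cT_v\dot v+O(s^2)$. The covariant derivative of $\cT_vw$ is $\cT_v\dot w$ plus an integral of curvature, of size $O(|v||w|)$. Hence, up to $O(s^2)$, the velocity of $x''=\exp_{x'}\cT_vw$ is the transport of $\dot v+\dot w$ along the broken geodesic $xx'x''$.

The triangle $xx'x''$ spans a ruled surface of area $O(s^2)$, so this transport is within $O(s^2)$ of transport along $[x,x'']$. Finally, by the Jacobi estimate, the derivative of $\exp_x^{-1}$ at $x''$ is within $O(s^2)$ of the inverse of that transport.
\end{proof}

\begin{lemma}\label{lem:gauss}
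Let $Z$ be a standard Gaussian vector in $\RR^N$. Suppose that $e\colon\RR^N\to\RR^N$ vanishes at $0$ and is $\ell$-Lipschitz on the ball of radius $2\sqrt N$ about $0$. Then the total variation distance between $Z+e(Z)$ and $Z$ is at most $C(\ell\sqrt N+1/N)$.
\end{lemma}

\begin{proof}
We may assume that $\ell\leq1/2$. The vector $Z$ leaves the ball with probability $O(1/N)$. So we may precompose $e$ with the nearest-point projection to the ball, and assume that it is $\ell$-Lipschitz everywhere. By change of variables and Gaussian integration by parts, the relative entropy of $Z+e(Z)$ with respect to $Z$ is
\[\EE\bigl[\tfrac12|e(Z)|^2+\operatorname{tr}de(Z)-\log\det(1+de(Z))\bigr]\leq2N\ell^2 .\]
Apply Pinsker's inequality.
\end{proof}

\begin{lemma}\label{lem:squares}
There are a number $\beta\leq C(n^{3/2}\tau^2+1/n)$ and a measure $\cQ$ on $X^4$, invariant under $\Gamma$ and under cyclic permutation of the coordinates, such that
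\begin{enumerate}
\item each corner of $\cQ$ is at most $\cM$;
\item if $f$ and $G$ are invariant functions with $0\leq G(x,z)\leq\min\{f(x),f(z)\}$ and $\int f<\infty$, then
\[\int G(x_0,x_2)\,d\cQ\geq\int G(x_0,x_2)\,d\cM(x_0,x_1,x_2)-5\beta\int f .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a point of $X$ according to volume, and two independent Gaussian vectors $u,u'$ at that point, each with covariance $\tau^2/2$ times the identity. Let $\cQ^0$ be the distribution of
\[(x_0,x_1,x_2,x_3)=(\exp u,\ \exp u',\ \exp(-u),\ \exp(-u')).\]
It has the symmetries of a square. Transport $-u$ and $u'$ to $x_0$, obtaining vectors $v$ and $w$. By invariance of Liouville measure, $x_0$ is distributed according to volume, and $v,w$ are again independent Gaussians with the same covariance. In exponential coordinates at $x_0$,
\[x_1=\Phi(v,w),\qquad x_2=2v,\qquad x_3=\Phi(v,-w).\]

The vector $Z=(v+w,v-w)/\tau$ is a standard Gaussian in $\RR^{2n}$. By Lemma \ref{lem:exp}, both $(x_1,x_3)/\tau$ and $(x_1,x_2-x_1)/\tau$ have the form $Z+e(Z)$ of Lemma \ref{lem:gauss}, with $\ell\leq Cn\tau^2$. Under $\cM$, two steps taken from $x_0$ are exactly Gaussian in these coordinates. Two successive steps from $x_0$ lead to $a$ and $\Phi(a,a')$ with $(a,a')/\tau$ standard Gaussian, and Lemma \ref{lem:gauss} also applies to $(a,\Phi(a,a')-a)/\tau$. Using the symmetries of $\cQ^0$, we conclude that each corner of $\cQ^0$ is within $\beta$ of $\cM$ in total variation, conditionally on any one of its three points.

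Let $\cM^0$ be the common corner of $\cQ^0$, and let $h$ be the density of $\min\{\cM^0,\cM\}$ with respect to $\cM^0$. Put $h_i=h(x_{i-1},x_i,x_{i+1})$ and $\cQ=h_0h_1h_2h_3\,\cQ^0$. Then (1) holds. Each corner involves $x_0$ or $x_2$, so the conditional bound gives $\int G\,(1-h_i)\,d\cQ^0\leq\beta\int f$ for each $i$. It also gives $\int G\,d\cQ^0\geq\int G\,d\cM-\beta\int f$. These five inequalities prove (2).
\end{proof}

\begin{theorem}\label{thm:pinched}
There is an absolute constant $C$ such that, if $M$ is a complete $n$-manifold of finite volume with sectional curvature in $[-b^2,-1]$ and $n\geq Cb^4$, then $\pi_1(M)$ has a pentagon subgroup. In particular, it is incoherent.
\end{theorem}

\begin{proof}
Rescale so that the curvature lies in $[-1,-b^{-2}]$, and write $M=\Gamma\backslash X$. By \cite{McKean}, $\lambda_0(X)\geq(n-1)^2/(4b^2)$. Take $\tau^2=1/\lambda_0(X)$. Then $n^{3/2}\tau^2\leq16b^2/\sqrt n$, which is as small as we wish when $n/b^4$ is large. In particular $\tau\leq1/(4\sqrt n)$, and Lemma \ref{lem:gap} gives $\|P\|\leq3/4$.

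After normalizing the volume of $M$, the operator $P$ is a walk over $\Gamma$. Lemma \ref{lem:squares} with $f=G=1$ gives $\xi(P)\leq5\beta$. This is less than $c/16$ when $n/b^4$ is large. Apply Theorem \ref{thm:walk}.
\end{proof}

\section{Coherent groups barely lower the spectrum}\label{sec:spectral}

In infinite volume we condition the Gaussian walk to stay over a compact set. The point is that its steps still almost commute, however large the volume.

\begin{theorem}\label{thm:spectral}
There is an absolute constant $C_1$ such that, if
\[\lambda_0(\Gamma\backslash X)<\lambda_0(X)-C_1n^{1.98},\]
then $\Gamma$ has a pentagon subgroup. In particular, it is incoherent.
\end{theorem}

\begin{proof}
Put $\eta=(\lambda_0(X)-\lambda_0(\Gamma\backslash X))/n^2$. Then $C_1n^{-1/50}<\eta\leq1/4$, so $n$ is large if $C_1$ is. Take $\tau^2=\eta/n^2$. Then $\beta\leq Cn^{-1/2}$ and $y=\tau^2\lambda_0(X)\leq\eta/4$. Lemma \ref{lem:gap} gives
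\[r\geq1-\tfrac12y+\tfrac12\eta^2,\qquad\|P\|\leq1-\tfrac12y+\tfrac38y^2+C\eta^2/n .\]
So $r-\|P\|\geq\frac25\eta^2$. Put $R=n^{1/6}$.

\medskip\noindent\emph{The conditioned walk.}
Let $S\subset\Gamma\backslash X$ be the image of a closed ball, with preimage $\widetilde S\subset X$. The operator $1_SP1_S$ on $L^2(S)$ has a bounded positive kernel. So its norm $r_S$ is an eigenvalue, with a positive eigenfunction $\phi$ of norm one. We regard $\phi$ as an invariant function on $X$, vanishing off $\widetilde S$. As the ball grows, $r_S$ tends to $r$. Fix $S$ with
\[r_S\geq\tfrac12,\qquad r_S\geq\|P\|+\tfrac13\eta^2,\qquad r^2/r_S^2\leq1+1/R .\]
Give $S$ the probability measure $\phi^2dx$. Then $P'f=P(\phi f)/(r_S\phi)$ is a walk on $\widetilde S$, and
\begin{equation}\label{eq:doob}
\|P'\|\leq\|P\|/r_S\leq1-\tfrac13\eta^2 .
\end{equation}

Write $\phi_i=\phi(x_i)$, and put $\nu=r_S^{-2}\phi_0\phi_2\,\cM(x_0,x_1,x_2)$. The restriction of $\nu$ to $\{x_1\in\widetilde S\}$ is the path measure of $P'$. The total mass of $\nu$ is $\|P\phi\|^2/r_S^2\leq1+1/R$.

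Call a step from $x$ to $x'$ \emph{good} if both points lie in $\widetilde S$ and $1/R\leq\phi(x)/\phi(x')\leq R$. For one stationary step of $P'$, the mean of $\phi(x)/\phi(x')$ is at most $1/r_S\leq2$. By symmetry and Markov's inequality, the step is good with probability at least $1-4/R$. Hence the paths with two good steps have $\nu$-mass at least $1-8/R$, and all the others have $\nu$-mass at most $9/R$.

\medskip\noindent\emph{Two of the four corners.}
Apply Lemma \ref{lem:squares}(2) with $f=R^2\phi^2$, taking $G=\phi_0\phi_2$ where $\max\{\phi_0,\phi_2\}\leq R^2\min\{\phi_0,\phi_2\}$ and $G=0$ elsewhere. It shows that $r_S^{-2}\phi_0\phi_2\,\cQ$ has mass at least $1-8/R-20R^2\beta$. The corners of this measure at $x_1$ and $x_3$ are at most $\nu$. Let $\cQ_1$ be its restriction to squares with four good sides. Then the corners of $\cQ_1$ at $x_1$ and $x_3$ are at most the path measure of $P'$, and the mass of $\cQ_1$ lies in $[1-\epsilon,1]$, where
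\[\epsilon=26/R+20R^2\beta\leq Cn^{-1/6}.\]
Let $\cQ_2$ be the restriction of $r_S^{-2}\phi_1\phi_3\,\cQ$ to the same squares. By cyclic symmetry it has the same mass, and its corners at $x_0$ and $x_2$ are at most the path measure. So $\min\{\cQ_1,\cQ_2\}$ is a square measure for $P'$.

\medskip\noindent\emph{Comparing the two measures.}
Their relative entropy is
\[\int\log\frac{d\cQ_1}{d\cQ_2}\,d\cQ_1=\int\log\frac{\phi_0}{\phi_1}\,d\cQ_1+\int\log\frac{\phi_2}{\phi_3}\,d\cQ_1 .\]
The law of one stationary step of $P'$, restricted to good steps, is symmetric. So $\log(\phi_0/\phi_1)$ has integral zero against it. The marginal of $\cQ_1$ on $(x_0,x_1)$ is bounded by this restricted law and falls short of it by mass at most $\epsilon$. As $|\log(\phi_0/\phi_1)|\leq\log R$ on good steps, the first integral on the right is at most $\epsilon\log R$. The same holds for the second.

By Pinsker's inequality, $\min\{\cQ_1,\cQ_2\}$ has mass at least $1-\epsilon-\sqrt{\epsilon\log R}$. Thus
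\[\xi(P')\leq Cn^{-1/12}\sqrt{\log n}\leq Cn^{-4/50}.\]
On the other hand, \eqref{eq:doob} gives $(1-\|P'\|)^2\geq\eta^4/9\geq C_1^4n^{-4/50}/9$. For large $C_1$, Theorem \ref{thm:walk} applies.
\end{proof}

\begin{cor}\label{cor:kleinian}
A torsion-free coherent discrete group $\Gamma<\mathrm{Isom}(\HH^n)$ has critical exponent $\delta(\Gamma)\leq(n-1)/2+\sqrt{C_1}\,n^{0.99}$.
\end{cor}

\begin{proof}
If $\delta(\Gamma)>(n-1)/2$, then $\lambda_0(\Gamma\backslash\HH^n)=\delta(\Gamma)(n-1-\delta(\Gamma))$ by \cite{Sullivan}. So $\lambda_0(\HH^n)-\lambda_0(\Gamma\backslash\HH^n)=(\delta(\Gamma)-(n-1)/2)^2$. Apply Theorem \ref{thm:spectral}.
\end{proof}

Our constants are large, so we say nothing about Question \ref{q:main} in small dimensions. We also do not know whether the bound on the dimension in Theorem \ref{thm:pinched} can be made independent of $b$. Curvature enters only through the construction of a walk. To extend the result to another class of hyperbolic groups, it would be enough to find a walk whose defect is small compared with the square of its spectral gap.

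\end{document}
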